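\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amscd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Db}{D^b_{\mathrm{coh}}}
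\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\perf}{perf}

\begin{document}

\title[Exotic dg-enhancements]{Exotic dg-enhancements For Compact K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F08, 18G80, 32J27, 16E40}

\begin{abstract}
We show that the coherent derived category of a compact K\"ahler manifold need not determine its dg-category of cohesive modules. For a very general complex torus of dimension at least three, and for certain simply connected K\"ahler manifolds, the derived category has infinitely many inequivalent dg-enhancements. For a suitable torus of dimension seven it has two $\CC$-linear enhancements, only one of which is Calabi-Yau. Thus the uniqueness theorems of Lunts-Orlov and Canonaco-Neeman-Stellari do not extend from algebraic to K\"ahler geometry. The new enhancements are obtained by cutting the manifold at a point and changing the gluing functor.
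\end{abstract}
\maketitle

\section{Introduction}

Descent, deformation theory, Hochschild homology and the moduli of objects of a derived category are all defined in terms of a dg-enhancement. One would therefore like to know whether the enhancement is determined by the triangulated category. Bondal, Larsen and Lunts \cite{BLL} conjectured that this is so for quasi-projective schemes. Lunts and Orlov \cite{LO} proved the conjecture, and after further work, including \cite{A}, the algebraic answer is now very general.

\begin{thm}[Canonaco, Neeman, Stellari; \cite{CNS}, Theorems A and B]\label{cns}
The bounded derived category of an abelian category has a unique dg-enhancement. So does the category of perfect complexes on a quasi-compact, quasi-separated scheme.
\end{thm}

For a compact complex manifold $X$ the relevant category is $\Db(X)$, the derived category of complexes of $\cO_X$-modules with bounded coherent cohomology. Its standard enhancement is Block's dg-category $\cP_X$ of cohesive modules over the Dolbeault algebra \cite{B,BR,BSW}. Ben-Bassat and Block \cite{BB} proved that cohesive modules satisfy descent for partitions of $X$, and illustrated how the gluing information is lost in the homotopy category. This leaves open whether $\cP_X$ can be recovered abstractly from $\Db(X)$. It can if $X$ is projective or $\dim X\le 2$. In those cases $\Db(X)$ is the derived category of coherent sheaves (see \cite{BV}, Section 5.2, for surfaces), so Theorem \ref{cns} applies.

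We prove that uniqueness fails in every dimension from three on. The following are special cases of our main result, Theorem \ref{main}.
\begin{enumerate}
\item If $T$ is a very general complex torus of dimension $n\geq 3$, then $\Db(T)$ has infinitely many pairwise inequivalent enhancements. The same holds for every manifold bimeromorphic to $T$ and, when $n$ is even, for the simply connected Kummer manifold of $T$.
\item If $\dim T=3$ and $E$ is an elliptic curve defined over $\QQ$, then $\Db(E^4\times T)$ has a $\CC$-linear enhancement which is not Calabi-Yau. It is not equivalent to the cohesive one, even over $\ZZ$.
\end{enumerate}
The enhancements in (1) are $\QQ$-linear. Statement (2) shows that uniqueness is not restored by insisting on $\CC$-linearity.

The construction uses a descent square modelled on the one in \cite{BB} for a closed subset and its complement. For a suitable point $x\in X$ we have
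\begin{equation}\label{square}
\begin{CD}
\cP_X @>>> \cL_X\\
@VVV @VVV\\
\cU_X @>>> \cG_X,
\end{CD}
\end{equation}
where $\cL_X$, $\cU_X$ and $\cG_X$ are the localizations of $\cP_X$ at $x$, away from $x$, and at the generic point. For a projective variety, $\cG_X$ would be the derived category of a field. For our manifolds it has indecomposable classes in $\Ext^{n-1}$, and these give Hochschild cocycles of arbitrarily negative degree. Multiplying one of them by a product of derivations, we obtain an automorphism of the generic category which agrees with the identity to high order. Gluing along this automorphism does not change the triangulated category. It does kill the class of $H^{\mathrm{top}}(\cO)$ in Hochschild homology, so the Serre trace does not lift to the new enhancement.

Non-unique enhancements were known for other kinds of triangulated categories. There are examples over $\ZZ$ due to Schlichting \cite{Sc}, over a field due to Rizzardo and Van den Bergh \cite{RV1}, and with a t-structure due to Rizzardo, Symons and Van den Bergh \cite{RSV}. To our knowledge, none of the earlier examples is the derived category of a complex manifold. The idea that Hochschild classes of large degree on a field are invisible to a triangulated structure is taken from \cite{RV1,RV2,RVN}. Homotopy fiber products are used in \cite{CNS} to prove uniqueness for schemes. The geometric input for our examples is the study of sheaves on general tori by Voisin \cite{Vo} and Verbitsky \cite{Ve}.

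Section \ref{HFP} describes the effect of changing a gluing functor. Section \ref{CUT} studies the square (\ref{square}), and Section \ref{TWIST} constructs the automorphism. The main theorem is proved in Section \ref{EXOTIC}, and the examples are given in Section \ref{TORI}.

\section{Review of Enhancements and Hochschild Complexes}

Throughout, $k$ is $\QQ$ or $\CC$, manifolds are connected, and unadorned tensor products are over $\CC$. Signs written $\pm$ are given by the Koszul rule.

\begin{defn}
An {\em enhancement} of a triangulated category $D$ is a pretriangulated dg-category $\cA$ with an exact equivalence $H^0\cA\simeq D$. Two enhancements are {\em equivalent} if their dg-categories are joined by a chain of $\ZZ$-linear quasi-equivalences. No compatibility with the equivalences to $D$ is required.
\end{defn}

This is the weakest of the usual notions of equivalence. Tensoring such a chain with $\QQ$ shows that equivalent $\QQ$-linear enhancements are quasi-equivalent over $\QQ$.

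\subsection{$A_\infty$-categories}
We use cohomologically unital $A_\infty$-categories with operations $\mu_1,\mu_2,\dots$, as in Chapter I of \cite{Se}. Over a field, each is quasi-isomorphic to a dg-category and to a minimal $A_\infty$-category, and quasi-equivalences have quasi-inverses. Minimal models and the functors comparing them are always chosen strictly unital. We write $\Tw\cA$ for the one-sided twisted complexes and $\perf\cA$ for the dg-category of perfect modules. Thus $H^0\perf\cA$ is the idempotent completion of $H^0\Tw\cA$, with its canonical triangulation \cite{BS}.

If $\cB$ is a dg-category, then $\cB\otimes\cA$ is an $A_\infty$-category with
\[
\mu_r(f_1\otimes a_1,\dots,f_r\otimes a_r)=\pm f_1\cdots f_r\otimes\mu_r(a_1,\dots,a_r)\qquad (r\geq2).
\]
The same formula extends functors and Hochschild cocycles from $\cA$ to $\cB\otimes\cA$. They extend further to twisted complexes by inserting the twisting matrices in all possible ways.

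Two $A_\infty$-categories {\em agree below order $q$} if they have the same objects, the same graded spaces of morphisms, and the same $\mu_r$ for $r<q$. We use the same term for functors. The next lemma is a form of \cite{Se}, Lemma 3.7; see also \cite{Mu,RV2}.

\begin{lem}\label{three}
Suppose that $\cA$ and $\cA'$ agree below order $4$. If $\cA$ is pretriangulated then so is $\cA'$, and $H^0\cA=H^0\cA'$ as triangulated categories.
\end{lem}
\begin{proof}
Shifts and zero objects are determined by the graded category $H^*\cA=H^*\cA'$. Let $g:A\to B$ be closed of degree zero, and let $C(g)$ be its cone, a twisted complex with two terms. For objects $V$ and $W$, the differential on morphisms $W\to C(g)$ involves only $\mu_1$ and $\mu_2$. Their composition with morphisms $V\to W$ involves only $\mu_2$ and $\mu_3$. A closed morphism $u:W\to C(g)$ is a homotopy equivalence exactly when composition with $u$ is a quasi-isomorphism for every $V$. So the same pairs $(W,u)$ represent $C(g)$ in both categories. They give the same triangle, because $B\to W$ is characterized by its composite with $u$, and $W\to A[1]$ is a component of $u$.
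\end{proof}

\subsection{Hochschild complexes}
Unless another field is indicated by a superscript, {\em Hochschild chains are formed over $\QQ$}. The unnormalized complex $C_*(\cA)$ is spanned by cyclically composable words $(a_0;a_1,\dots,a_s)$ with a marked letter $a_0$. Its differential applies the $\mu_r$ to blocks of cyclically consecutive letters. A functor acts by cutting the cyclic word into blocks and applying its components to them. In both cases the block containing $a_0$ gives the new marked letter.

The words with at most $r$ letters form a subcomplex $F_rC_*(\cA)$. It depends only on $\mu_1,\dots,\mu_r$ and is preserved by functors. A closed endomorphism $f$ of degree $i$ is a cycle with one letter, and defines a class $[f]\in HH_{-i}(\cA)$.

We call $\cA\to\cA'$ a {\em localization at} a full subcategory $\cS$ if it identifies $H^0\Tw\cA'$, up to direct summands, with the Verdier quotient of $H^0\Tw\cA$ by the thick subcategory generated by $\cS$. By Keller's theorem \cite{K1}, Hochschild homology is Morita invariant, and a localization gives an exact triangle
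\begin{equation}\label{loc}
C_*(\cS)\to C_*(\cA)\to C_*(\cA').
\end{equation}

A Hochschild cochain has {\em order at least $q$} if its components with fewer than $q$ inputs vanish. This property is preserved by pullback along functors, by morphisms of $A_\infty$-bimodules, and by cup product with any cochain. For a dg-category we write the cap product as
\begin{equation}\label{cap}
\theta\cap(f_0;f_1,\dots,f_s)=\sum_i\pm\bigl(\theta(f_{i+1},\dots,f_s)f_0;f_1,\dots,f_i\bigr).
\end{equation}

\subsection{Cohesive modules}\label{trace}
Let $M$ be a compact complex manifold of dimension $N$. A cohesive module on $M$ is a bounded graded smooth vector bundle with a flat $\overline\partial$-superconnection. These form an enhancement $\cP_M$ of $\Db(M)$ \cite{B,BR,BSW}. Given a holomorphic $N$-form $\Omega$, put
\[
\Tr(f)=\int_M\Omega\wedge\str(f)
\]
for an endomorphism $f$ of degree $N$. This vanishes on coboundaries and graded commutators. Extended by zero to longer words, it is a chain map $C_*(\cP_M)\to\CC[-N]$. On cohomology, $\Tr(f)$ is the Serre trace of $f\otimes\Omega$. Hence the pairing $\Tr(gf)$ between $\Ext^i(E,E')$ and $\Ext^{N-i}(E',E)$ is perfect whenever $\Omega$ has no zero on the support of $E'$.

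\section{Regluing a Homotopy Fiber Product}\label{HFP}

Let $F:\cL\to\cG$ and $G:\cU\to\cG$ be $A_\infty$-functors between dg-categories. The bimodule $\cG(F-,G-)$ defines an upper triangular $A_\infty$-category containing $\cL$ and $\cU$. We define $\cL\times^h_\cG\cU$ to be the category of two-term twisted complexes $(A,B,\phi)$ over it in which $A\in\cL$, $B\in\cU$, and $\phi:FA\to GB$ is a homotopy equivalence. Its morphism spaces are
\[
\cL(A,A')\oplus\cU(B,B')\oplus\cG(FA,GB')[-1].
\]
For dg-functors this is the model of \cite{Dr} used in Section 4 of \cite{BB}. In general its operation $\mu_r$ involves only the components of $F$ and $G$ with at most $r$ inputs.

Now consider a commutative square of pretriangulated $\CC$-linear dg-categories and dg-functors
\begin{equation}\label{abstract}
\begin{CD}
\cC @>>> \cL\\
@VVV @VV{F}V\\
\cU @>{G}>> \cG.
\end{CD}
\end{equation}
We use the same letter for an object of $\cC$ and for its images.

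\begin{ass}\label{sq}\
\begin{enumerate}
\item For any two objects of $\cC$, the square of morphism complexes is homotopy Cartesian.
\item There is a full subcategory $\cS\subset\cC$ on which $\cC\to\cL$ is cohomologically fully faithful, such that $\cC\to\cU$ and $F$ are localizations at $\cS$.
\end{enumerate}
\end{ass}

By (1) there is a Mayer-Vietoris boundary map
\[
\partial:H^{i-1}\cG(E,E)\to H^i\cC(E,E).
\]
Let $\Phi_0:\cG\to\cG$ be a strictly unital $\CC$-linear $A_\infty$-functor isomorphic to the identity. Let $\Phi:\cG\to\cG$ be a $k$-linear $A_\infty$-functor which agrees with $\Phi_0$ below some order $q\geq4$. We define $\cC_\Phi$ to be the full subcategory of the homotopy fiber product of $\Phi F$ and $\Phi_0G$ on the objects $(E,E,\id)$, $E\in\cC$.

\begin{prop}\label{reglue}
Under Assumption \ref{sq} the following hold.
\begin{enumerate}
\item $\cC_\Phi$ agrees below order $q$ with $\cC_{\Phi_0}$, which is quasi-equivalent to $\cC$ over $\CC$. Hence $\cC_\Phi$ is pretriangulated, and $H^0\cC_\Phi\simeq H^0\cC$ as $\CC$-linear triangulated categories.
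\item Suppose that $y\in HH_*(\cG)$ comes from $HH_*(\cC)$ and that $\Phi_*y-y=[h]$ for some $E\in\cC$ and $h\in H^*\cG(E,E)$. Then $[\partial h]=0$ in $HH_*(\cC_\Phi)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By Assumption \ref{sq}(1), the functor $f\mapsto(f,f,0)$ from $\cC$ to the homotopy fiber product of $F$ and $G$ is cohomologically fully faithful. The functor $\Phi_0$ induces a quasi-isomorphism of bimodules $\cG(F-,G-)\to\cG(\Phi_0F-,\Phi_0G-)$. Together these give a quasi-equivalence $\cC\to\cC_{\Phi_0}$ commuting with the projections to $\cL$ and $\cU$. The agreement below order $q$ follows from the definition of the fiber product. Now apply Lemma \ref{three}.

(2) On homotopy categories, the projections of $\cC_\Phi$ to $\cL$ and $\cU$ are those of $\cC$. So $\cC_\Phi\to\cU$ is a localization at the objects of $\cS$, and $\cC_\Phi\to\cL$ is cohomologically fully faithful on these objects. The functor $\Phi F$ is also a localization at $\cS$, since $\Phi$ is a quasi-equivalence. The square formed by $\cC_\Phi$, $\cL$, $\cU$ and $\cG$ commutes up to its tautological natural isomorphism. By (\ref{loc}), its square of Hochschild complexes is homotopy Cartesian. This gives an exact sequence
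\[
HH_{i+1}(\cL)\oplus HH_{i+1}(\cU)\xrightarrow{\Phi_*F_*-G_*}HH_{i+1}(\cG)\xrightarrow{\ \partial_\Phi\ }HH_i(\cC_\Phi).
\]
The square of endomorphism complexes of $E$ maps to the square of Hochschild complexes as the words with one letter. It is the same for $\Phi$ as for $\Phi_0$, so $\partial_\Phi[h]=[\partial h]$. Finally, $y$ lies in the images of both $F_*$ and $G_*$. Hence $\Phi_*y-y$ is killed by $\partial_\Phi$.
\end{proof}

\section{Cutting at a Point}\label{CUT}

From now on $X$ is a compact complex manifold of dimension $n\geq3$ with a point $x$ such that the following holds.

\begin{ass}\label{conditions}\
\begin{enumerate}
\item The point $x$ is isolated in every proper closed analytic subset of $X$ that contains it.
\item Every reflexive coherent sheaf on $X$ is locally free at $x$.
\item There is a nonzero holomorphic $n$-form on $X$.
\end{enumerate}
\end{ass}

By (1), all meromorphic functions on $X$ are constant, since a nonconstant one would have a level set or polar set through $x$. So $H^0(X,\omega_X)$ and $H^n(X,\cO)$ are one-dimensional.

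\subsection{The descent square}
Let $\cS_X\subset\cP_X$ consist of the objects with cohomology supported in $\{x\}$. Let $\cT_X$ consist of those whose support does not contain $x$. We form Drinfeld's quotients \cite{Dr}
\[
\cU_X=\cP_X/\cS_X,\qquad \cL_X=\cP_X/\cT_X
\]
by freely adjoining contracting homotopies, and we let $\cG_X$ be the result of adjoining both families of homotopies. This defines the square (\ref{square}). By Assumption \ref{conditions}(1), an object with support different from $X$ is a direct sum of an object of $\cS_X$ and an object of $\cT_X$. So $H^0\cG_X$ is the quotient of $\Db(X)$ by all such objects.

\begin{lem}\label{descent}
The square (\ref{square}) satisfies Assumption \ref{sq}, with $\cS=\cS_X$.
\end{lem}
\begin{proof}
The morphism complexes between $\cS_X$ and $\cT_X$ are acyclic in both directions, because the supports are disjoint. This gives (2). The map $\cL_X(E,E')\oplus\cU_X(E,E')\to\cG_X(E,E')$ has kernel $\cP_X(E,E')$. Its cokernel is spanned by the composites which involve homotopies from both families. Filter the cokernel by the number of homotopies. Each graded piece is a sum of tensor products having an acyclic factor, so the cokernel is acyclic. This gives (1).
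\end{proof}

Let $\cQ$ be one of $\cU_X,\cL_X,\cG_X$. Call a coherent ideal $I$ {\em admissible} if the support of $\cO/I$ is, respectively, contained in $\{x\}$, disjoint from $\{x\}$, or different from $X$. We write $\Ext_\cQ$ for the cohomology of morphism complexes in $\cQ$.

\begin{lem}\label{ext}
For coherent sheaves $A$ and $B$ we have
\[
\Ext^i_\cQ(A,B)=\varinjlim_{I\ \mathrm{admissible}}\Ext^i(IA,B).
\]
If $A$ is torsion-free, this group vanishes unless $0\le i\le n-1$.
\end{lem}
\begin{proof}
The maps $IA\to A$ become invertible in $\cQ$. So for the formula it is enough to show that $\varinjlim\Ext^*(IA,W)=0$ for every coherent sheaf $W$ which is killed in $\cQ$. Fix an admissible $I$ which annihilates $W$. The stalks of $\varinjlim_s\mathcal Ext^i(I^sA,W)$ vanish by Deligne's formula \cite{De} over the noetherian local rings of $X$. Since cohomology on $X$ commutes with filtered colimits, the local-to-global spectral sequence gives the claim.

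The groups $\Ext^i(IA,B)$ vanish for $i>n$, and $\Ext^n(IA,B)$ is dual to the finite-dimensional space $\Hom(B,IA\otimes\omega_X)$. Choose a point $p$ whose ideal $\fm_p$ is admissible. If $A$ is torsion-free, the subspaces $\Hom(B,\fm_p^sIA\otimes\omega_X)$ have zero intersection, so they vanish for large $s$. Hence the colimit is zero for $i=n$.
\end{proof}

Let $S$ and $S'$ be reflexive, and put $\fm=\fm_x$. The ideals $\fm^sI$, with $I$ admissible for $\cL_X$, are cofinal among those admissible for $\cG_X$. They give exact sequences
\[
0\to\fm^sIS\to IS\to S/\fm^sS\to0.
\]
Since $S'$ is free at $x$, we have $\Ext^i(S/\fm^sS,S')=0$ for $i<n$. Therefore
\begin{equation}\label{compare}
\begin{gathered}
\Ext^i_{\cL_X}(S,S')\to\Ext^i_{\cG_X}(S,S')\\
\text{is bijective for $i\le n-2$ and injective for $i=n-1$.}
\end{gathered}
\end{equation}
For $S=S'=\cO$ these sequences also give a polar part map
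\[
\Ext^{n-1}_{\cG_X}(\cO,\cO)\to H_x:=\varinjlim_s\Ext^n(\cO/\fm^s,\cO)
\]
with kernel $\Ext^{n-1}_{\cL_X}(\cO,\cO)$. Taking $I=\cO$, we see that the polar parts of the classes coming from $\cU_X$ form the kernel of $H_x\to H^n(X,\cO)$. This kernel is infinite-dimensional.

\subsection{The generic category}
Call a nonzero reflexive sheaf {\em irreducible} if it has no coherent subsheaf of smaller positive rank. By induction on the rank, the irreducible sheaves generate $H^0\cG_X$ as a triangulated category. By Lemma \ref{ext}, a nonzero morphism between two of them in $H^0\cG_X$ is generically bijective, hence invertible. The characteristic polynomial of an endomorphism has meromorphic coefficients, which must be constant. Subtracting a root of it, we see that every endomorphism is a scalar.

Choose one irreducible sheaf in each isomorphism class of $H^0\cG_X$, including $\cO$. Let $\cG_0$ and $\cL_0$ be minimal models of the full subcategories of $\cG_X$ and $\cL_X$ on these sheaves. Their morphisms lie in degrees $0,\dots,n-1$, and those of degree zero are multiples of the identities. For $\cL_0$ this uses (\ref{compare}).

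Define the {\em weight} of a word $(a_1,\dots,a_r)$ to be $\sum(\deg a_i-1)$. On a word of weight $w$, the operation $\mu_r$ takes a value of degree $w+2$, and a component of a functor takes a value of degree $w+1$. In particular, the morphisms of positive degree form an ideal. So there is a strict functor $\pi$ from $\cG_0$ to vector spaces which sends $\cO$ to $\CC$, and which kills the other objects and all morphisms of positive degree. We write $\pi^*\CC$ for the bimodule $\Hom(\pi-,\pi-)$.

\begin{lem}\label{classes}
For every $j\geq2$ there are $h_0,h_1,\dots,h_j\in\Ext^{n-1}_{\cG_X}(\cO,\cO)$ with the following properties.
\begin{enumerate}
\item $\partial h_0\neq0$ in $H^n(X,\cO)$.
\item There are normalized $\CC$-multilinear Hochschild cocycles $t_1,\dots,t_j$ of $\cG_0$ with values in $\pi^*\CC$, of degree $2-n$, such that $t_a(h_b)=\delta_{ab}$ for $1\le a,b\le j$.
\item The word $\zeta=(h_1;h_2,\dots,h_j)$ is a cycle in $C_*(\cG_0)$, and its class in $HH_*(\cG_X)$ comes from $HH_*(\cP_X)$.
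\end{enumerate}
\end{lem}
\begin{proof}
By Lemma \ref{ext}, $\Ext^n(\cO,\cO)$ vanishes in $\cL_X$ and in $\cU_X$. So $\partial$ maps onto $H^n(X,\cO)$, which gives $h_0$. Choose $h_1,\dots,h_j$ to be the images of classes in $\Ext^{n-1}_{\cU_X}(\cO,\cO)$ with linearly independent polar parts. They are then linearly independent modulo $\Ext^{n-1}_{\cL_X}(\cO,\cO)$.

(2) Let $B(\cG_0)$ be the reduced bar complex over $\CC$. It is spanned by the composable words from $\cO$ to $\cO$ in letters of positive degree, and it is graded by weight. A normalized cocycle of degree $2-n$ with values in $\pi^*\CC$ is a linear form on $B^{n-2}(\cG_0)$ which vanishes on boundaries. So we must show that a combination $h$ of $h_1,\dots,h_j$ which is a boundary is zero.

The functor $\cL_0\to\cG_0$ induces a chain map $\beta:B(\cL_0)\to B(\cG_0)$ which preserves the filtration by length. Its associated graded map is a sum of tensor products of the maps (\ref{compare}). Words of weight $n-3$ have letters of degree at most $n-2$, so $\beta$ is bijective in that weight. In weight $n-2$ the associated graded map is injective. Now suppose that $h=du$, and write $u=\beta(u_0)$. Then $h=\beta(du_0)$ has length at most one, so $du_0$ has length at most one. Thus $h$ comes from $\Ext^{n-1}_{\cL_X}(\cO,\cO)$, and $h=0$.

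(3) A word of $r\geq2$ letters of degree $n-1$ has weight $r(n-2)\geq n-1$. The values of operations and of functors on it have degree at least $n$, so they vanish in our minimal models. Hence $\zeta$ is a cycle, and it is the image of the corresponding cycle in a minimal model of $\cU_X(\cO,\cO)$. The latter defines a class in $HH_{-j(n-2)-1}(\cU_X)$. By (\ref{loc}), the obstruction to lifting this class to $\cP_X$ lies in $HH_{-j(n-2)-2}(\cS_X)$.

The category $\cS_X$ is generated by the skyscraper sheaf at $x$. It is Morita equivalent to the category of perfect complexes on $\mathbb A^n_\CC$ supported at the origin. So
\[
HH_i(\cS_X)\cong H^n_{\{0\}}\bigl(\mathbb A^n_\CC,\Omega^{i+n}_{\mathbb A^n_\CC/\QQ}\bigr),
\]
which is zero for $i<-n$. Since $j(n-2)+2\geq2n-2>n$, the obstruction vanishes.
\end{proof}

\section{Twisting the Gluing Functor}\label{TWIST}

Let $Y$ be a smooth projective complex variety of dimension $d$, defined over $\QQ$, with trivial canonical bundle. We treat two cases together:
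\begin{enumerate}
\item[(a)] $Y$ is a point, $k=\QQ$, and $q\geq4$ is a multiple of $n-2$;
\item[(b)] $d\geq4$, $2d$ is a multiple of $n-2$, $k=\CC$, and $q=d$.
\end{enumerate}
In either case we define the integer $j\geq2$ by
\begin{equation}\label{degree}
d+q=(j-1)(n-2).
\end{equation}
Put $\cB=\cP_Y$, $M=Y\times X$ and $N=d+n$.

\subsection{A cocycle of high order}

\begin{lem}\label{theta}
There are a $k$-multilinear Hochschild cocycle $\theta$ of $\Tw\cB$, of degree $d+q$ and order at least $q$, and a cycle $c\in C_q(\cB)$, such that
\[
\theta\cap c=[z]\quad\text{in }HH_{-d}(\cB)
\]
for a nonzero $z\in H^d(Y,\cO)=\Ext^d(\cO_Y,\cO_Y)$.
\end{lem}
\begin{proof}
Write $Y=Y_0\times_\QQ\CC$. By GAGA, Morita invariance and the K\"unneth formula,
\[
HH_*(\cB)=HH_*(Y_0)\otimes_\QQ\Omega^*_{\CC/\QQ},\qquad HH_i(Y_0)=\bigoplus_aH^a(Y_0,\Omega^{a+i});
\]
see \cite{K2,W}. It follows that $HH_*(\cB)\to HH^\CC_*(\cB)$ is surjective, and is bijective in degree $-d$. In that degree both groups are one-dimensional over $\CC$. Since the trace $\Tr_Y$ of Subsection \ref{trace} is nonzero on $H^d(Y,\cO)$, every element of $HH_{-d}(\cB)$ has the form $[z]$. So it suffices to arrange that $\Tr_Y(\theta\cap c)\neq0$.

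Let $K$ be the function field of $Y$; in case (a), $K=\CC$. Let $\cV$ be the dg-category, with zero differential, of finite-dimensional graded $K$-vector spaces with chosen homogeneous bases. It is quasi-equivalent to the category of perfect complexes over $K$. Restriction to the generic point therefore gives a $\CC$-linear $A_\infty$-functor $\rho:\Tw\cB\to\cV$.

Choose $c$ so that $\rho_*c$ is nonzero in $HH^k_q(\cV)=\Omega^q_{K/k}$. In case (a) any nonzero element of $\Omega^q_{\CC/\QQ}$ will do. In case (b) take a lift of the volume form of $Y$.

A $k$-derivation of $K$, applied to matrix entries, is a Hochschild $1$-cocycle of $\cV$. For derivations $D_1,\dots,D_q$, the cocycle $\theta_K=D_1\cup\dots\cup D_q$ has exactly $q$ inputs. Its cap product with $\Omega^q_{K/k}$ is contraction with $D_1\wedge\dots\wedge D_q$, up to a nonzero constant. So we can choose the $D_i$, and a $\CC$-linear map $\psi:K\to\CC$, with $\psi(\theta_K\cap\rho_*c)\neq0$.

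By Serre duality, $\Tr_Y$ identifies the diagonal bimodule $\Tw\cB[d]$ with the $\CC$-linear dual of $\Tw\cB$. Hence for every $\CC$-linear bimodule $\cM$ the map
\[
\Hom(\cM,\Tw\cB[d])\to HH^\CC_0(\Tw\cB,\cM)^*,\qquad \kappa\mapsto\Tr_Y\circ\kappa_*,
\]
is bijective, where $\Hom$ is taken in the derived category of bimodules. Let $\kappa:\rho^*\cV\to\Tw\cB[d]$ be an $A_\infty$-morphism of bimodules corresponding to the linear form
\[
HH_0^\CC(\Tw\cB,\rho^*\cV)\xrightarrow{\rho_*}HH^\CC_0(\cV)=K\xrightarrow{\psi}\CC.
\]
Then $\theta=\kappa_*\rho^*\theta_K$ has degree $d+q$ and order at least $q$. Naturality of the cap product gives $\Tr_Y(\theta\cap c)=\pm\psi(\theta_K\cap\rho_*c)\neq0$.
\end{proof}

\subsection{The automorphism}
Apply $\Tw(\cB\otimes-)$ to the square (\ref{square}), and denote the result as in (\ref{abstract}). Tensoring with $\cB$ is exact on morphism complexes and preserves localizations (\cite{Dr}, 1.6.3). So the new square satisfies Assumption \ref{sq}, with $\cS=\cB\otimes\cS_X$.

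\begin{lem}\label{product}
The exterior product gives $\perf\cC\simeq\cP_M$. In case (a), it gives $\cC\simeq\cP_X$.
\end{lem}
\begin{proof}
The second statement is clear. In general the functor is cohomologically fully faithful by the K\"unneth formula. Since $Y$ is smooth and projective, its diagonal lies in the thick subcategory generated by objects $E\boxtimes E'$ on $Y\times Y$. So every $A\in\Db(M)$ lies in the thick subcategory generated by the objects $E\boxtimes Rp_{X*}(p_Y^*E'\otimes A)$. The second factors have bounded coherent cohomology by Grauert's theorem.
\end{proof}

Put $\cG'=\Tw(\cB\otimes\cG_0)$. The minimal model gives a quasi-equivalence $\iota:\cG'\to\cG$, and $\pi$ extends to a strict functor $\pi:\cG'\to\Tw\cB$. Take $h_a$ and $t_a$ from Lemma \ref{classes}. The cocycle $t_1\cup\dots\cup t_j$ extends to a cocycle $t$ of $\cG'$ with values in $\pi^*\Tw\cB$, of degree $-j(n-2)$.

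Let $\cJ\subset\cG'$ consist of the matrices whose entries have the form $f\otimes h_0$. An operation of $\cG_0$ whose inputs include $h_0$ and another letter of positive degree is zero. This follows from strict unitality if some input is an identity, and otherwise from the fact that the value has degree at least $n$. Consequently $\cJ$ is a sub-bimodule of the diagonal, isomorphic to $\pi^*\Tw\cB[1-n]$, and every operation with two inputs in $\cJ$ vanishes. Define the $\cJ$-valued cocycle
\[
\xi=(\pi^*\theta\cup t)\otimes h_0.
\]
It has order at least $q$. By (\ref{degree}) its degree is
\[
d+q-j(n-2)+n-1=1.
\]

\begin{lem}\label{action}
The formula $\Theta=\id+\xi$ defines a $k$-linear $A_\infty$-functor $\cG'\to\cG'$ which agrees with the identity below order $q$. The K\"unneth product $y=c\times\zeta\in HH_*(\cG')$ satisfies
\[
\Theta_*y-y=\pm[z\otimes h_0].
\]
\end{lem}
\begin{proof}
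In the functor equations for $\id+\xi$, the terms linear in $\xi$ say that $\xi$ is a cocycle. The terms of higher degree in $\xi$ are operations with two inputs in $\cJ$, so they vanish. This proves the first statement.

The $\QQ$-span of $1,h_1,\dots,h_j$ is a graded subalgebra of $\cG_0(\cO,\cO)$ with no higher operations. So $y$ is represented by the usual shuffle product. A word $(f_0;f_1,\dots,f_s)$ of $c$ contributes the words with marked letter $f_0\otimes h_1$, followed by a shuffle of
\[
(f_1\otimes1,\dots,f_s\otimes1)\quad\text{with}\quad(1\otimes h_2,\dots,1\otimes h_j).
\]
All the objects involved have zero twisting matrix.

We determine the blocks of such a word on which $\xi$ can be nonzero. The cochain $\pi^*\theta$ vanishes if any input involves some $h_b$. Each $t_a$ is normalized and supported in weight $n-2$, so among the subwords in question it is nonzero only on a single letter involving $h_a$. The block must therefore consist of some letters $f\otimes1$, followed by the letters involving $h_1,\dots,h_j$, consecutively and in this order. In particular $\xi$ is applied at most once in each term of $\Theta_*y$. Moreover only the shuffle
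\[
(f_0\otimes h_1;1\otimes h_2,\dots,1\otimes h_j,f_1\otimes1,\dots,f_s\otimes1)
\]
contributes to $\Theta_*y-y$, and it does so through the blocks
\[
(f_{i+1}\otimes1,\dots,f_s\otimes1,f_0\otimes h_1,1\otimes h_2,\dots,1\otimes h_j).
\]
Its contribution is
\[
\sum_i\pm\bigl(\theta(f_{i+1},\dots,f_s)f_0\otimes h_0;f_1\otimes1,\dots,f_i\otimes1\bigr).
\]
The letters $f_{i+1},\dots,f_s$ have been moved past both the word $(h_1,\dots,h_j)$, of weight $j(n-2)$, and the cochain $t$, of degree $-j(n-2)$. These two signs cancel. So the signs are those of (\ref{cap}), up to one overall sign depending only on $n$, $j$ and the degrees of $c$ and $\theta$.

Thus $\Theta_*y-y$ is obtained from $\pm\theta\cap c$ by multiplying the marked letter by $h_0$. This operation is a chain map $C_*(\cB)\to C_*(\cG')$, up to shift and sign. Lemma \ref{theta} now gives the result.
\end{proof}

\section{Exotic Enhancements}\label{EXOTIC}

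We keep the notation of Section \ref{TWIST}. Let $\iota'$ be a strictly unital quasi-inverse of $\iota$, and put
\[
\Phi_0=\iota\,\iota',\qquad \Phi=\iota\,\Theta\,\iota'.
\]
These functors agree below order $q$. We write $\cC_q$ for the category $\cC_\Phi$ of Section \ref{HFP}.

\begin{prop}\label{dies}
The $k$-linear $A_\infty$-category $\cC_q$ agrees below order $q$ with a $\CC$-linear model of $\cC$, and $H^0\cC_q\simeq H^0\cC$ as $\CC$-linear triangulated categories. There is a nonzero $\tau\in\Ext^N(\cO_M,\cO_M)$ with $[\tau]=0$ in $HH_{-N}(\cC_q)$.
\end{prop}
\begin{proof}
The first statement is Proposition \ref{reglue}(1). By Lemma \ref{classes}(3) and naturality of the K\"unneth product, $\iota_*y$ comes from $HH_*(\cC)$. By Lemma \ref{action} and Proposition \ref{reglue}(2), the class of
\[
\tau=\partial(z\otimes h_0)=\pm z\otimes\partial h_0
\]
vanishes in $HH_*(\cC_q)$. Both $z$ and $\partial h_0$ are nonzero, so $\tau\neq0$.
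\end{proof}

The class of $\tau$ in $HH_*(\cP_M)$ is nonzero, since $\Tr(\tau)\neq0$. However, an equivalence of enhancements need not preserve $\cO_M$, or take sheaves to sheaves. The next lemma deals with this. Recall that $H^0(M,\omega_M)$ is spanned by a single form $\Omega$.

\begin{lem}\label{distinguish}
Let $\cA$ and $\cA'$ be pretriangulated $\QQ$-linear $A_\infty$-categories with homotopy category $\Db(M)$, and let $r\geq1$. Suppose that:
\begin{enumerate}
\item a cocycle representing a nonzero $\tau\in\Ext^N(\cO_M,\cO_M)$ is a boundary in $F_rC_*(\cA)$;
\item there is a $\QQ$-linear chain map $F_rC_*(\cA')\to\CC[-N]$ which induces $\Tr$ on every $\Ext^N(E,E)$.
\end{enumerate}
Then $\cA$ and $\cA'$ are not quasi-equivalent.
\end{lem}
\begin{proof}
Suppose that $\Psi:\cA\to\cA'$ is a quasi-equivalence. For $f\in\Ext^N(E,E)$ put $\sigma(f)=\Tr(\Psi f)$. Then $\sigma$ is additive and $\sigma(fg)=\pm\sigma(gf)$. Since $\Psi$ preserves $F_r$, we have $\sigma(\tau)=0$. The finite-dimensional $\CC$-algebra $\End(\Psi\cO)$ is a field, so it equals $\CC$. Hence $\Psi(\lambda\tau)$ is a scalar multiple of $\Psi\tau$ for each $\lambda\in\CC$, and $\sigma$ vanishes on $\Ext^N(\cO,\cO)=\CC\tau$. By cyclicity it vanishes on $\Ext^N(\cO^a,\cO^a)$ for all $a$.

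Let $Q$ be a sheaf of finite length, and choose a surjection $e:\cO^a\to Q$. Since $\Ext^{N+1}$ vanishes on coherent sheaves, every element of $\Ext^N(Q,Q)$ has the form $ew$ with $w\in\Ext^N(Q,\cO^a)$. We get $\sigma(ew)=\pm\sigma(we)=0$.

Next let $A$ be any coherent sheaf. We claim that $\Ext^N(A,A)$ consists of sums of composites $vu$, where $u:A\to Q$, $v\in\Ext^N(Q,A)$, and $Q$ has finite length. Indeed, by Serre duality, a morphism $A\to A\otimes\omega_M$ orthogonal to all such composites vanishes modulo every power of every maximal ideal, so it is zero. Since $\sigma(vu)=\pm\sigma(uv)=0$, the map $\sigma$ vanishes on $\Ext^N(A,A)$. The same then holds for shifts of sheaves.

Finally, choose $p\in M$ with $\Omega(p)\neq0$, and an object $P$ such that $\Psi P$ is isomorphic to the skyscraper sheaf at $p$. The lowest nonzero cohomology sheaf of $P$ gives a nonzero morphism $f:E\to P$, where $E$ is a shift of a sheaf. By Subsection \ref{trace}, there is $g\in\Ext^N(P,E)$ with $\Tr(\Psi g\circ\Psi f)\neq0$. Thus $\sigma(gf)\neq0$, although $gf\in\Ext^N(E,E)$. This is a contradiction.
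\end{proof}

\begin{thm}\label{main}
Let $X$ be a compact complex manifold of dimension $n\geq3$ which satisfies Assumption \ref{conditions}.
\begin{enumerate}
\item[(a)] The category $\Db(X)$ has infinitely many pairwise inequivalent $\QQ$-linear enhancements.
\item[(b)] Let $Y$ be a smooth projective variety of dimension $d\geq4$, defined over $\QQ$, with trivial canonical bundle, and suppose that $n-2$ divides $2d$. Then the $\CC$-linear triangulated category $\Db(Y\times X)$ has a $\CC$-linear enhancement which is not equivalent to $\cP_{Y\times X}$.
\end{enumerate}
\end{thm}
\begin{proof}
(a) Let $q\geq4$ be a multiple of $n-2$. By Lemma \ref{product} and Proposition \ref{dies}, $\cC_q$ has homotopy category $\Db(X)$, and it satisfies condition (1) of Lemma \ref{distinguish} for some finite $r=r(q)$. If $q'>r(q)$, then $F_{r(q)}C_*(\cC_{q'})$ coincides with the corresponding complex for a model of $\cP_X$. Pulling back the chain map $\Tr$ to that model, we see that $\cC_{q'}$ satisfies condition (2). So $\cC_q$ and $\cC_{q'}$ are not quasi-equivalent. Choose $q_1<q_2<\cdots$ with $q_{i+1}>r(q_i)$, and take dg-models of the categories $\cC_{q_i}$.

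(b) Let $\cA=\perf\cC_d$. Its homotopy category is the idempotent completion of $H^0\cC_d\simeq H^0\cC$, which is $\Db(M)$ by Lemma \ref{product}. By Proposition \ref{dies}, $\cA$ satisfies condition (1) of Lemma \ref{distinguish} for some $r$. The category $\cP_M$ satisfies condition (2) for every $r$.
\end{proof}

\section{The Case of Tori and Kummer Manifolds}\label{TORI}

Call a complex torus $T$ of dimension $n$ {\em generic} if it has no nonzero rational class of type $(p,p)$ for $0<p<n$. A very general torus is generic. The proper analytic subsets of a generic torus are finite, because on a compact K\"ahler manifold every subvariety has a nonzero class. We use the following result, which rests on a theorem of Bando and Siu.

\begin{thm}[Verbitsky \cite{Ve}, Proposition 3.3; see also \cite{Vo} and \cite{Me}, Proposition 2.5]\label{verb}
On a generic complex torus of dimension at least three, every reflexive coherent sheaf is locally free.
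\end{thm}

\begin{cor}\label{examples}
Let $T$ be a generic torus of dimension $n\geq3$. Let $X$ be a compact complex manifold which is bimeromorphic to $T$ or, if $n$ is even, to $T/\{\pm1\}$. Then $X$ satisfies Assumption \ref{conditions}. In particular, $\Db(X)$ has infinitely many inequivalent enhancements.
\end{cor}
\begin{proof}
There is a compact manifold $W$ with a modification $g:W\to T$ and a generically finite surjection $f:W\to X$. Choose $w\in W$ such that $f$ is a local isomorphism at $w$ and $g$ is an isomorphism over a neighborhood of $g(w)$. Put $x=f(w)$.

If $Z\subset X$ is a proper analytic subset containing $x$, then $g(f^{-1}Z)$ is finite, so $x$ is isolated in $Z$. If $S$ is reflexive on $X$, then $(g_*f^*S)^{\vee\vee}$ is locally free by Theorem \ref{verb}, and its germ at $g(w)$ is the germ of $S$ at $x$. Finally, the volume form of $T$ is invariant under $-1$ when $n$ is even, and it then extends to any resolution of $T/\{\pm1\}$. Since $h^{n,0}$ is a bimeromorphic invariant of manifolds, condition (3) holds in both cases.
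\end{proof}

For even $n$ the corollary applies to the Kummer manifold, which is the quotient by $-1$ of the blow-up of $T$ at its $2$-torsion points. This manifold is K\"ahler and simply connected \cite{Sp}. Take $n=4$, and let $Y$ be the Fermat sextic in $\mathbb P^5$. Then Theorem \ref{main}(b) gives a simply connected compact K\"ahler manifold of dimension eight whose derived category has two inequivalent $\CC$-linear enhancements.

A proper $\CC$-linear dg-category $\cA$ is (weakly) {\em Calabi-Yau of dimension $N$} if $\cA[N]$ is quasi-isomorphic as a bimodule to the linear dual $\cA^*$. If $M$ has trivial canonical bundle, then $\cP_M$ has this property. Our last example shows that the property is not determined by the triangulated category.

\begin{cor}
Let $E$ be an elliptic curve defined over $\QQ$, let $T$ be a generic torus of dimension three, and let $M=E^4\times T$. Then $\Db(M)$ has a $\CC$-linear enhancement which is not Calabi-Yau.
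\end{cor}
\begin{proof}
Let $\cA$ be the enhancement of Theorem \ref{main}(b), with $Y=E^4$. The Serre functor of $\Db(M)$ is $[7]$, so $\cA$ could only be Calabi-Yau of dimension $7$. A quasi-isomorphism $\cA[7]\to\cA^*$ corresponds to a linear form on $HH^\CC_{-7}(\cA)$ which induces perfect pairings on cohomology. Such a form is nonzero on $[\tau]$, because $\End(\cO_M)=\CC$. But $[\tau]$ vanishes in $HH_{-7}(\cA)$ by Proposition \ref{dies}, and hence in $HH^\CC_{-7}(\cA)$.
\end{proof}

\begin{rem}
As noted in the introduction, enhancements are unique in dimensions one and two. So the bound $n\geq3$ in Corollary \ref{examples} is optimal. The enhancements in that corollary use derivations of $\CC$ over $\QQ$. We do not know the smallest dimension in which uniqueness fails among $\CC$-linear enhancements; the last corollary shows that it is at most seven.
\end{rem}

\end{document}
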